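# Hotelling's test is a proper Bayes test at every fixed noncentrality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the problem of testing whether a $p$-dimensional Gaussian vector with unknown covariance is centered. Hotelling's $T^2$ test is admissible, but the known proofs use alternatives whose noncentrality tends to infinity or to zero. They leave open whether another test can improve on it at all the alternatives with a given noncentrality. We prove that this is impossible, for any dimension $p\ge2$, any level and any noncentrality, as soon as the sample size satisfies $n\ge 2p$. More precisely, we show that the test is Bayes for two probability measures, one on the null hypothesis and one on the given noncentrality contour. The proof combines a maximum principle along nested Gaussian regression models, an energy inequality and a fixed point argument. The range $p<n<2p$ is not settled.

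**Keywords:** Hotelling's test, admissibility, least favorable priors, Gaussian design, nested models.

## 1 Introduction

### 1.1 Testing model

We observe an $n\times p$ matrix $\mathbf X$ whose rows are independent with distribution $\mathcal N_p(\xi,\Sigma)$, where $n>p$. Both the mean $\xi$ and the nonsingular matrix $\Sigma$ are unknown, and we want to test $\xi=0$. Put
$$S=\mathbf X^\top\mathbf X,\qquad z=\mathbf X^\top\mathbf 1/\sqrt n,\qquad \Omega=\Sigma^{-1},\qquad \theta=\sqrt n\,\Omega\xi .$$
The *noncentrality* is $\delta=\theta^\top\Omega^{-1}\theta=n\,\xi^\top\Sigma^{-1}\xi$. The density of $\mathbf X$ is
$$(2\pi)^{-np/2}e^{-\delta/2}\,|\Omega|^{n/2}E_{S,z}(\Omega,\theta),\qquad E_{S,z}(\Omega,\theta):=\exp\Big[-\tfrac12\operatorname{tr}(S\Omega)+z^\top\theta\Big].\tag{1}$$

Hotelling's test rejects for large values of $R:=z^\top S^{-1}z=T^2/(n-1+T^2)$. Its power depends only on $\delta$. Given $\delta_0>0$, we study the problem
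$$\theta=0\qquad\text{against}\qquad(\Omega,\theta)\in\Gamma:=\{\delta=\delta_0\}.\tag{2}$$
The set $\Gamma$ is called a *contour*.

### 1.2 Connection with regression on a Gaussian design

The statistic $R$ measures the least squares fit of the vector $\mathbf 1/\sqrt n$ by the Gaussian design $\mathbf X$. It splits as $R=r_1+\dots+r_p$, where $r_j$ is the gain in fit between the nested models $\{1,\dots,j-1\}$ and $\{1,\dots,j\}$.

Verzelen's analysis of model selection on a Gaussian design [15] rests on the following fact: whatever the covariance, the signal that a model leaves out acts on that model as an independent Gaussian noise. A similar mechanism governs the vector $(r_j)$, as Lemma 2.1 shows. In our setting, part of a Gaussian noise can be turned into signal on the last coordinate, and the rest is passed on, as noise, to the next smaller model. Iterating this exchange gives a maximum principle.

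### 1.3 Bayes character and admissibility

Hotelling's test is uniformly most powerful among the tests whose power depends only on $\delta$ (Simaika [13]). Among all tests, Stein [14] proved that it is admissible against $\delta>0$. His argument lets $\delta$ go to infinity, and he discusses its limitations in the last section of his paper. Kiefer and Schwartz [7] proved that the test is proper Bayes, using priors of the form $\Omega=I+vv^\top$ with $\theta$ proportional to $v$. These priors spread $\delta$ over a range that reaches down to zero.

Neither result applies to (2), or to any interval $0<\delta_1\le\delta\le\delta_2<\infty$. They are compatible with the existence of a test that beats $T^2$ at all the effect sizes of practical interest. For $p=1$, Lehmann and Stein [8] excluded this possibility by proving that Student's test is admissible on each contour.

For $p\ge2$, the work on (2) has concerned the weaker maximin property. Giri, Kiefer and Stein [6] established it for $p=2$, $n=3$, and Shalaevskii [12] for $p=2$ and any $n$. Local, asymptotic and approximate versions are in [5, 9], and a recent account is in [10]. The difficulty is that the linear group is not amenable, so that the Hunt–Stein theorem does not apply. These authors work instead with the triangular subgroup, which amounts to using improper priors. Such priors bound the minimal power of a competitor. They do not exclude a competitor that is never worse than $T^2$ on $\Gamma$ and is sometimes better.

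To our knowledge, it was not known for any $p\ge2$ whether Hotelling's test is admissible in (2), or whether it is proper Bayes there. We answer both questions positively for all $n\ge2p$.

### 1.4 Organization of the paper and some notations

Section 2 reduces the problem to an integral equation. The main results are in Section 3, and the two estimates behind them are in Section 4. Section 5 contains a discussion. The proofs are given in Section 6 and in the Appendix.

We write $|A|$ for the absolute value of the determinant of $A$, and $\mathcal S$ for the cone of positive definite matrices. For $r\in\mathbb R_+^p$, let $|r|_1=\sum_j r_j$ and $\Delta_s=\{r\in\mathbb R^p_+:|r|_1=s\}$. We use four groups:

- $G$, the invertible $p\times p$ matrices;
- $\mathbb T$, the upper triangular matrices with positive diagonal;
- $\mathbb O$, the orthogonal matrices;
- $\mathbb O_1$, the stabilizer in $\mathbb O$ of the first basis vector $\mathbf e_1$.

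The symbols $dB$ and $dg$ denote a Haar measure on the unimodular group $G$, and $*$ is the convolution on $G$. We write $\langle h,\mu\rangle=\int h\,d\mu$. Finally, $L$ is a positive constant that may depend on $n,p,\alpha,\delta_0$ and may change from line to line. Further dependencies are written $L(\cdot)$.

## 2 Testing procedure

Fix a level $\alpha\in(0,1)$.

> **Hotelling's test**
> 1. Compute $R=z^\top S^{-1}z$.
> 2. Let $c\in(0,1)$ be the $(1-\alpha)$-quantile of the $\mathrm{Beta}(p/2,(n-p)/2)$ distribution.
> 3. Set $\varphi_\alpha:=\mathbf 1_{\{R>c\}}$.

The boundary of the rejection region is $\mathcal X_c:=\{(S,z):S\in\mathcal S,\ z^\top S^{-1}z=c\}$. For a signed measure $\psi$ on $\mathcal X_c$, we define, whenever the integral converges,
$$f_\psi(\Omega,\theta):=\int E_{S,z}(\Omega,\theta)\,\psi(dS,dz).$$
The map $B\mapsto(BB^\top,\sqrt{\delta_0}\,B\mathbf e_1)$ identifies $G/\mathbb O_1$ with $\Gamma$. The restrictions of $|\Omega|^{n/2}f_\psi$ to the two hypotheses are
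$$F_\psi(B):=|B|^nf_\psi(BB^\top,\sqrt{\delta_0}\,B\mathbf e_1),\qquad N_\psi(\Omega):=|\Omega|^{n/2}f_\psi(\Omega,0).$$

We look for an integrable function $h$ on $G$ and a finite measure $\Pi\ge0$ on $\mathcal S$ such that
$$\int_G hF_\psi\,dB=\int_{\mathcal S}N_\psi\,d\Pi\qquad\text{for all finite, compactly supported }\psi\text{ on }\mathcal X_c.\tag{3}$$
For point masses $\psi$, this says that two mixtures of the densities (1) coincide on $\mathcal X_c$. If $h$ is positive and even, it follows that $\varphi_\alpha$ is a Bayes test. The difficulty is to obtain positivity and integrability together.

Let us first compute $f_\psi$ for the measures adapted to the nested models. For $a>0$, put
$$\Phi_a(x):={}_1F_1(a;\tfrac12;x)=\sum_{m\ge0}\frac{(a)_m}{(1/2)_m}\frac{x^m}{m!}.$$
Given $a_1,\dots,a_p>0$ and $r,b\in\mathbb R_+^p$, let $\tau_j=r_1+\dots+r_j$, with $\tau_0=0$, and
$$K(r,b):=\prod_{j=1}^pe^{b_j\tau_{j-1}}\Phi_{a_j}(b_jr_j).\tag{4}$$
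For a finite signed measure $\nu$ on $\Delta_c$, we write $\Psi_\nu(b):=\int K(r,b)\,\nu(dr)$.

**Lemma 2.1.** *For any such $\nu$, there is a signed Radon measure $\psi_\nu$ on $\mathcal X_c$ such that, for all $U\in\mathbb T$ and $\eta\in\mathbb R^p$,*
$$f_{\psi_\nu}(UU^\top,U\eta)=\Psi_\nu(b)\prod_{j=1}^pU_{jj}^{\,1-j-2a_j},\qquad b_j=\eta_j^2/2 .$$
*Moreover, $|\psi_\nu|\le\psi_{|\nu|}$.*

The proof is in the Appendix. For $2a_j=n-j+1$, the kernel $K$ is that of Giri, Kiefer and Stein [6]. The factor $e^{b_j\tau_{j-1}}$ is the Laplace transform of a Gaussian variable. It is the noise that the signal $\eta_j$ induces on the model $\{1,\dots,j-1\}$.

Our strategy has three steps. An energy inequality provides many integrable solutions $h$ of (3), with no control on their sign. The maximum principle shows that every nonnegative, moderately growing eigenmeasure of the triangular group gives a positive integral to one of them. A fixed point argument then shows that some average of their translates is positive everywhere.

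## 3 Bayes character and admissibility

### 3.1 Priors on a single contour

We work under the following assumption.

$(\mathbb H)$: $p\ge2$ and $n\ge2p$.

**Theorem 3.1.** *Assume $(\mathbb H)$, and let $\alpha\in(0,1)$ and $\delta_0>0$. There exist a probability measure $\Pi_0$ on $\{\theta=0\}$, a probability measure $\Pi_1$ on $\Gamma$ and a number $\lambda>0$ with the following property. If $m_0$ and $m_1$ are the corresponding marginal densities of $\mathbf X$, then*
$$\operatorname{sign}\big[m_1(\mathbf X)-\lambda m_0(\mathbf X)\big]=\operatorname{sign}(R-c)\qquad\text{for every $\mathbf X$ of rank }p .$$
*Moreover, $\Pi_1$ is orthogonally invariant and has a positive continuous density with respect to the $G$-invariant measure of $\Gamma$.*

**Comments.**

- The result is exact and non-asymptotic. There is no restriction on $\alpha$ or $\delta_0$.
- The pair $(\Pi_0,\Pi_1)$ is least favorable in (2), and both priors have total mass one. The Hunt–Stein theorem plays no role in the proof.
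- In contrast with [7], the noncentrality is not random under $\Pi_1$.

### 3.2 Application to admissibility

Let $\beta(\delta_0)$ be the power of $\varphi_\alpha$ on $\Gamma$.

**Corollary 3.2.** *Assume $(\mathbb H)$. Let $\varphi$ be a possibly randomized test such that $\mathbb E_{\Omega,0}[\varphi]\le\alpha$ for all $\Omega$, and $\mathbb E_{\Omega,\theta}[\varphi]\ge\beta(\delta_0)$ for all $(\Omega,\theta)\in\Gamma$. Then $\varphi=\varphi_\alpha$ almost everywhere.*

Hence Hotelling's test is admissible against any set of alternatives that contains a contour. It is also the *unique* maximin test in (2). Any other test of level $\alpha$ is strictly less powerful than $T^2$ somewhere on *every* contour. This applies for instance to the tests that first select a few variables, which are studied by Perlman [11].

## 4 Energy inequality and maximum principle

### 4.1 From the contour to its interior

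Let $\mathcal D:=\{(\Omega,\theta):\Omega\in\mathcal S,\ \delta<\delta_0\}$. For $t>0$, put
$$w_t(B):=|B|^t\,|I+BB^\top|^{-t},\qquad w:=w_{p-1/2},\qquad \bar w:=w_{p-3/4}.$$
We also need the weight
$$W(\Omega):=|\Omega|^k\left(\frac{|\Omega|}{|I+\Omega|}\right)^{2p-1},\qquad k:=n-\frac{3p+1}2 .$$
Under $(\mathbb H)$, we have $k>0$ and $2k+2>p$. Define
$$\|F\|_G^2:=\int_Gw^2F^2\,dB,\qquad\|f\|_{\mathcal D}^2:=\int_{\mathcal D}Wf^2\,d\Omega\,d\theta .$$
Let $\mathcal E$ be the closure, for $\|\cdot\|_G$, of the space of functions $F_\psi$ with $\psi$ finite and compactly supported. Its elements are right $\mathbb O_1$-invariant.

**Proposition 4.1.** *Assume $(\mathbb H)$. There is a bounded and one-to-one linear operator $\mathcal P:\mathcal E\to L^2(\mathcal D,W)$ such that $\mathcal PF_\psi=f_\psi$ for all finite, compactly supported $\psi$.*

The operator $\mathcal P$ solves a Dirichlet problem for a first order system that is symmetric positive in the sense of Friedrichs [3]. We do not claim that $\mathcal P$ preserves positivity in general. The next result shows that it does on the functions of Lemma 2.1.

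### 4.2 A maximum principle along nested models

**Proposition 4.2.** *Let $a_1,\dots,a_p\ge1$ and $c,s>0$.*

1. *If $\nu$ is a finite signed measure on $\Delta_c$ and $\Psi_\nu\ge0$ on $\Delta_s$, then $\Psi_\nu\ge0$ on $\{b\in\mathbb R_+^p:|b|_1\le s\}$.*
2. *The restrictions of the functions $\Psi_\nu$ to $\Delta_s$ are dense in $C(\Delta_s)$.*

No relation between the $a_j$ is required. This matters because the fixed point argument produces exponents that we do not choose.

## 5 Discussion and concluding remarks

We have shown that, for $n\ge2p$, the admissibility of Hotelling's test does not depend on very large or very small alternatives. The test cannot be improved even at one prescribed noncentrality.

The range $p<n<2p$ remains open. Our proof uses $n\ge2p$ through the inequality $2k+2>p$, which makes a prior of Kiefer–Schwartz type square integrable against $1/W$. We do not know whether the conclusion can fail below this threshold.

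The priors are obtained by compactness and separation, and we have no closed formula for them. We have also restricted ourselves to the one-sample problem. Extensions to nuisance means and to the multiple correlation test are not proved here.

## 6 Proofs

### 6.1 Some notations and analytic tools

On $\mathbb T$, we write $dU$ for the Lebesgue measure and $d_\ell U=\prod_jU_{jj}^{-(p-j+1)}dU$ for the left Haar measure. Let $dO$ be the Haar probability of $\mathbb O$. Every $B\in G$ is uniquely a product $B=UO$, and we normalize $dB=d_\ell U\,dO$. For $s\in\mathbb R^p$, put $\chi_s(U):=\prod_jU_{jj}^{s_j}$.

If $\mu$ is a measure on $G$, then $g\mu$ is its image under $B\mapsto gB$. If $\psi$ is a measure on $\mathcal X_c$, then $g\psi$ is $|g|^{-n}$ times its image under $(S,z)\mapsto(g^{-\top}Sg^{-1},g^{-\top}z)$. With these conventions,
$$f_{g\psi}(\Omega,\theta)=|g|^{-n}f_\psi(g^{-1}\Omega g^{-\top},g^{-1}\theta),\qquad F_{g\psi}(B)=F_\psi(g^{-1}B),\qquad N_{g\psi}(\Omega)=N_\psi(g^{-1}\Omega g^{-\top}).\tag{5}$$

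For $(S,z)\in\mathcal X_c$ and $\delta\le\delta_0$, we have $|z^\top\theta|^2\le\theta^\top S\theta\le\delta_0\operatorname{tr}(S\Omega)$. Hence, for a finite and compactly supported $\psi$, the function $f_\psi$ decays exponentially in $\operatorname{tr}\Omega$ on $\mathcal D\cup\Gamma$, and $F_\psi$ is bounded.

**Lemma 6.1.** *The function $w_t$ is bounded and $\mathbb O$-bi-invariant. It satisfies $w_t(B^{-1})=w_t(B)$ and*
$$w_t(gB)\vee w_t(Bg)\le(\|g\|\vee\|g^{-1}\|)^{pt}\,w_t(B),\tag{6}$$
*where $\|\cdot\|$ is the operator norm. The ratio $w/\bar w$ is bounded and tends to $0$ at infinity in $G$. For $t>(p-1)/2$,*
$$\int_{\mathbb T}\chi_s\,w_t\,d_\ell U<\infty\iff p-j-t<s_j<t-j+1\ \text{ for all }j.\tag{7}$$
*In particular, $w$ and $\bar w$ are integrable on $G$.*

The proof is in the Appendix. We fix a nonzero, nonnegative $\kappa\in C_c(G)$. Recall that $(\kappa*\mu)(x)=\int\kappa(xB^{-1})\,\mu(dB)$. We set $\kappa*\psi:=\int\kappa(g)\,g\psi\,dg$, so that $F_{\kappa*\psi}=\kappa*F_\psi$.

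**Lemma 6.2.** *We have $\|\kappa(\cdot\,B^{-1})\|_G\le Lw(B)$, and $\|\kappa*\mu\|_G\le L\langle w,|\mu|\rangle$ for any signed measure $\mu$. If nonnegative measures $\mu_m$ converge vaguely to $\mu$ and $\sup_m\langle\bar w,\mu_m\rangle<\infty$, then $\|\kappa*\mu_m-\kappa*\mu\|_G\to0$.*

*Proof.* The first bound follows from (6), and the second from Minkowski's inequality. For the last claim, multiply the measures by a continuous, compactly supported cutoff. Since $w=o(\bar w)$, the discarded parts are uniformly small for a large enough cutoff. The convolutions of the remaining parts converge pointwise, are uniformly bounded, and have a common compact support. ∎

### 6.2 Proof of Theorem 3.1 and Corollary 3.2

**Proof of Theorem 3.1.** We state the main steps as lemmas and prove them afterwards.

Let $\mathcal H$ be the set of continuous, right $\mathbb O_1$-invariant functions $h$ on $G$ such that $h/w$ is bounded and (3) holds for some finite measure $\Pi\ge0$. This set is a convex cone. By (5) and (6), it is stable under $h\mapsto h(g\,\cdot)$. The measure associated with $h(g\,\cdot)$ is the image of $\Pi$ under $\Omega\mapsto g^{-1}\Omega g^{-\top}$.

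Put $\Lambda:=2\int\bar w\,dB$. By (6), there is $\ell>0$ such that $\bar w*w\ge\ell\,\bar w$. Let $\mathcal B$ be the set of nonnegative, right $\mathbb O_1$-invariant Radon measures $\mu$ on $G$ such that
$$\langle w,\mu\rangle=1\qquad\text{and}\qquad\langle\bar w,g\mu\rangle\le\frac\Lambda\ell\,\langle w,g\mu\rangle\quad\text{for all }g\in G.\tag{8}$$

Taking $g=I$ gives $\langle\bar w,\mu\rangle\le\Lambda/\ell$. Since $w=o(\bar w)$, the map $\mu\mapsto\langle h,\mu\rangle$ is vaguely continuous on $\{\mu\ge0:\langle\bar w,\mu\rangle\le\Lambda/\ell\}$ whenever $h$ is continuous and $h/w$ is bounded. The left side of the inequality in (8) is lower semicontinuous in $\mu$. Hence $\mathcal B$ is convex and vaguely compact. The group $G$ acts on it by
$$g\star\mu:=g\mu/\langle w,g\mu\rangle,$$
and this action is continuous in each variable.

We call a measure *triangular* if it has the form $\chi_s(U)\,d_\ell U\,\phi(dO)$, where $\phi$ is a finite measure on $\mathbb O$ that is invariant under left multiplication by the diagonal sign matrices.

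**Lemma 6.3.** *Any nonempty, compact, convex and $\star$-stable subset of $\mathcal B$ contains a triangular measure.*

**Lemma 6.4.** *For any triangular $\mu\in\mathcal B$, there is $h\in\mathcal H$ with $\langle h,\mu\rangle>0$.*

Consider the set $\{\mu\in\mathcal B:\langle h,\mu\rangle\le0\text{ for all }h\in\mathcal H\}$. It is compact, convex and $\star$-stable, so it is empty by these two lemmas. By compactness, there are $h_1,\dots,h_m\in\mathcal H$ such that the compact convex set $\{(\langle h_i,\mu\rangle)_{i\le m}:\mu\in\mathcal B\}$ does not meet $(-\infty,0]^m$. Separating these two sets gives a nonnegative combination $h\in\mathcal H$ of the $h_i$ such that
$$\langle h,\mu\rangle>0\qquad\text{for all }\mu\in\mathcal B.\tag{9}$$

Next, define the finite $\mathbb O$-bi-invariant measure
$$\rho:=dO+\sum_{j\ge1}\Lambda^{-j}\,\bar w^{*j}\,dg .$$
For $B\in G$, let $\mu_B$ be the image of the product of $\rho$ and the Haar probability of $\mathbb O_1$ under $(g,O)\mapsto gBO$.

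**Lemma 6.5.** *For any $B\in G$, the measure $\mu_B/\langle w,\mu_B\rangle$ belongs to $\mathcal B$.*

By (9), the function
$$h^\circ(B):=\int h(gB)\,\rho(dg)=\langle h,\mu_B\rangle$$
is positive everywhere. It is also continuous, integrable, left $\mathbb O$-invariant and right $\mathbb O_1$-invariant. Integrating (3) for $h(g\,\cdot)$ with respect to $\rho(dg)$ shows that $h^\circ$ satisfies (3) with a finite measure $\Pi^\circ\ge0$. This measure is nonzero because $h^\circ>0$.

Let $\Pi_1$ be the normalized image of $h^\circ dB$ on $\Gamma$, and let $\Pi_0$ be the normalization of $\Pi^\circ$. Taking for $\psi$ a point mass in (3) and using (1), we get a constant $\lambda>0$ such that $m_1=\lambda m_0$ on $\mathcal X_c$. Here we regard $m_0$ and $m_1$ as functions of $(S,z)$.

Any $(S,z)$ can be written $(S,xz')$ with $(S,z')\in\mathcal X_c$ and $x=\sqrt{R/c}$. The density $m_0$ does not depend on $x$. Since $h^\circ(-B)=h^\circ(B)$,
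$$m_1(S,xz')=L\int|\Omega|^{n/2}e^{-\operatorname{tr}(S\Omega)/2}\cosh(x\,z'^\top\theta)\,d\Pi_1 ,$$
which is strictly increasing in $x\ge0$. Hence $m_1-\lambda m_0$ has the sign of $x-1$. ∎

**Proof of Lemma 6.3.** The argument is the classical search for a fixed ray in an invariant cone; see Furstenberg [4].

Let $\mathcal C\subset\mathcal B$ be nonempty, compact, convex and $\star$-stable under a one-parameter group $(g_t)$. By the Schauder–Tychonoff theorem, each map $g_{2^{-m}}\star{}$ has a fixed point in $\mathcal C$. The sets of fixed points are compact and decrease with $m$. An element $\mu$ of their intersection is fixed by every $g_t\star{}$, so that $g_t\mu=e^{\omega t}\mu$ for some real $\omega$. The elements of $\mathcal C$ that satisfy this relation with this $\omega$ form a nonempty compact convex set, by which we replace $\mathcal C$.

We first apply this step to the groups $g_t=I+t\,\mathbf e_i\mathbf e_j^\top$ with $i<j$, by decreasing order of $j-i$. By (6), $e^{\omega t}=\langle w,g_t\mu\rangle\le L(1+|t|)^{p^2}$ for all real $t$, so $\omega=0$. At each stage, the groups already treated generate a normal subgroup of $\mathbb T$. The current set is therefore still stable under $\mathbb T$.

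We then apply the step to the $p$ coordinate subgroups of the positive diagonal matrices, which commute. We obtain a measure $\mu$ that each $U\in\mathbb T$ multiplies by a constant, which is a character depending only on the diagonal of $U$. Averaging $\mu$ over the diagonal sign matrices preserves this property and stays in the initial set. By uniqueness of the Haar measure of $\mathbb T$, the result is triangular. ∎

**Proof of Lemma 6.4.** Write $\mu=\chi_s(U)\,d_\ell U\,\phi(dO)$, where $\phi\ne0$.

*Step 1: $\kappa*\mu\in\mathcal E$ and $\mathcal P(\kappa*\mu)\ge0$.* Since $\langle\bar w,\mu\rangle<\infty$, the criterion (7) gives $s_j<p-j+1/4$. Define $2a_j:=n-j+1-s_j$. Then $2a_j>n-p+3/4>2$, so Proposition 4.2 applies.

For $O\in\mathbb O$, let $b(O):=(\delta_0O_{j1}^2/2)_{j\le p}\in\Delta_{\delta_0/2}$. By Lemma 2.1,
$$F_{\psi_\nu}(UO)=\chi_s(U)\,\Psi_\nu(b(O)).$$
The measure $\phi$ is invariant under $\mathbb O_1$ on the right and under signs on the left. It is therefore determined by its image under $b(\cdot)$. The image of $dO$ has full support in $\Delta_{\delta_0/2}$. Hence $\phi$ is a weak limit of measures $\phi_m(b(O))\,dO$, with $\phi_m$ continuous and positive.

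By the second part of Proposition 4.2, we may take $\phi_m=\Psi_{\nu_m}$ on $\Delta_{\delta_0/2}$. Put $\psi_m:=\psi_{\nu_m}$. By the first part of Proposition 4.2 and Lemma 2.1, $f_{\psi_m}\ge0$ on $\mathcal D$. By (5), the same holds for $f_{\kappa*\psi_m}$.

Fix $m$ and restrict $\psi_m$ to an increasing sequence of compact sets that exhausts $\mathcal X_c$. We have $F_{|\psi_m|}(UO)\le L(m)\chi_s(U)$, and this bound is integrable against $w$. By dominated convergence and Lemma 6.2, the functions $\kappa*F_\psi$ of these restrictions $\psi$ converge to $\kappa*F_{\psi_m}$ for $\|\cdot\|_G$. The functions $f_{\kappa*\psi}$ converge pointwise to $f_{\kappa*\psi_m}$. Thus
$$\kappa*F_{\psi_m}\in\mathcal E\qquad\text{and}\qquad\mathcal P(\kappa*F_{\psi_m})=f_{\kappa*\psi_m}\ge0 .$$

Finally, the nonnegative measures $F_{\psi_m}dB$ converge vaguely to $\mu$, and their integrals of $\bar w$ are bounded. Lemma 6.2 and the continuity of $\mathcal P$ conclude the step.

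*Step 2: a square integrable prior on $\mathcal D$.* For a nonnegative $\zeta\in C_c(\mathcal S)$, extended by zero, put
$$q(\Omega,\theta):=\int_{1/\delta_0}^{2/\delta_0}\zeta(\Omega-\tau\theta\theta^\top)\,d\tau .$$
This is a mixture of priors of the type introduced by Kiefer and Schwartz [7]. It vanishes outside $\mathcal D=\{\Omega\succ\theta\theta^\top/\delta_0\}$.

Since $\kappa*\mu\neq0$ and $\mathcal P$ is one-to-one, the nonnegative function $\mathcal P(\kappa*\mu)$ is not zero. The function $q$ is positive at $(\Omega,\theta)$ as soon as $\zeta(\Omega-\theta\theta^\top/\delta_0)>0$. We can thus choose $\zeta$ so that
$$\int_{\mathcal D}q\,\mathcal P(\kappa*\mu)>0.\tag{10}$$

The integrand defining $q$ vanishes unless $\operatorname{tr}\Omega-\tau\|\theta\|^2$ lies in a bounded interval. Therefore $q\le L(\zeta)(1+\|\theta\|^2)^{-1}$. Moreover, $\int q\,d\Omega=L(\zeta)$ for every $\theta$, and $W\ge L(\zeta)^{-1}(1+\|\theta\|^2)^k$ on the support of $q$. As $2k+2>p$,
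$$\int_{\mathcal D}\frac{q^2}W\le L(\zeta)\int_{\mathbb R^p}(1+\|\theta\|^2)^{-1-k}\,d\theta<\infty.\tag{11}$$

For $(S,z)\in\mathcal X_c$, a Gaussian integration gives
$$\int E_{S,z}(\Omega_0+\tau\theta\theta^\top,\theta)\,d\theta=e^{c/(2\tau)}\int E_{S,z}(\Omega_0+\tau\theta\theta^\top,0)\,d\theta .$$
Let $\Pi'$ be the image of the measure $e^{c/(2\tau)}\zeta(\Omega_0)\,|\Omega_0+\tau\theta\theta^\top|^{-n/2}\,d\tau\,d\Omega_0\,d\theta$ under the map $(\tau,\Omega_0,\theta)\mapsto\Omega_0+\tau\theta\theta^\top$. It is finite because $n>p$. For any finite, compactly supported $\psi$, we get
$$\int_{\mathcal D}q\,f_\psi=\int N_\psi\,d\Pi' .\tag{12}$$

*Step 3: construction of $h$.* By (11), the linear form $F\mapsto\int_{\mathcal D}q\,\mathcal PF$ is bounded on $\mathcal E$. Let $F^\circ\in\mathcal E$ be its Riesz representative, and define
$$h(B):=\int_Gw^2(x)F^\circ(x)\,\kappa(xB^{-1})\,dx .$$
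This function is continuous and right $\mathbb O_1$-invariant. By Lemma 6.2, $h/w$ is bounded. By Fubini's theorem,
$$\langle h,\mu'\rangle=\int_{\mathcal D}q\,\mathcal P(\kappa*\mu')$$
whenever $\langle w,|\mu'|\rangle<\infty$ and $\kappa*\mu'\in\mathcal E$.

Taking $\mu'=F_\psi\,dB$ and using (12) and (5), we obtain
$$\int hF_\psi\,dB=\int N_{\kappa*\psi}\,d\Pi'=\iint\kappa(g)\,N_\psi(g^{-1}\Omega g^{-\top})\,dg\,\Pi'(d\Omega).$$
This is (3) with a finite nonnegative measure, so $h\in\mathcal H$. Taking $\mu'=\mu$ and using (10) gives $\langle h,\mu\rangle>0$. ∎

**Proof of Lemma 6.5.** By the singular value decomposition, $\mathbb O$-bi-invariant functions are invariant under transposition. Since transposition reverses convolutions, such functions commute for $*$. The function $\mu_B*w$ is bounded and bi-invariant.

The definition of $\rho$ gives $\bar w*\rho\le\Lambda\rho$, and hence $\bar w*\mu_B\le\Lambda\mu_B$. It follows that
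$$\ell\,\mu_B*\bar w\le\mu_B*\bar w*w=(\mu_B*w)*\bar w=\bar w*\mu_B*w\le\Lambda\,\mu_B*w .$$
By Lemma 6.1, $(\mu_B*w_t)(g^{-1})=\langle w_t,g\mu_B\rangle$. This yields (8). ∎

**Proof of Corollary 3.2.** The function $(\varphi_\alpha-\varphi)(m_1-\lambda m_0)$ is nonnegative by Theorem 3.1. Its integral is nonpositive by the assumptions on $\varphi$. It therefore vanishes almost everywhere. Since $\{R=c\}$ is negligible, $\varphi=\varphi_\alpha$ almost everywhere. ∎

### 6.3 Proof of Proposition 4.1

Let $\psi$ be finite and compactly supported. Put $f=f_\psi$ and
$$y(\Omega,\theta):=\int S^{-1}z\,E_{S,z}(\Omega,\theta)\,d\psi\in\mathbb R^p .$$
Denote by $\partial=(\partial_{ij})$ the symmetric gradient with respect to $\Omega$, normalized by $\partial\operatorname{tr}(S\Omega)=S$. As $z^\top S^{-1}z=c$ on $\mathcal X_c$,
$$\operatorname{div}_\theta y=cf,\qquad\frac{\partial f}{\partial\theta_i}=-2\sum_j\partial_{ij}y_j .\tag{13}$$
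By the symmetry of $\partial_{ij}$, it follows that
$$\operatorname{div}_\theta(fy)+\sum_{i,j}\partial_{ij}(y_iy_j)=cf^2.\tag{14}$$

With $v:=\Omega^{-1}\theta$, we have $\nabla_\theta\delta=2v$ and $\partial\delta=-vv^\top$. Moreover,
$$\partial W=W\Big[k\,\Omega^{-1}+(2p-1)\big(\Omega^{-1}-(I+\Omega)^{-1}\big)\Big]\succ0 .$$

*Boundedness.* For $0<\varepsilon<\delta_0$, let $J(\delta):=1\wedge[(\delta_0-\delta)_+/\varepsilon]$. Extend $WJ(\delta)$ by zero outside $\mathcal D$. This function is continuous. Its gradient is polynomially bounded, because $\|v\|^2\le\delta_0\|\Omega^{-1}\|$ on $\mathcal D$ and $W$ contains a power of $|\Omega|$ larger than one. Since $f$ and $y$ decay exponentially on $\mathcal D$, we may multiply (14) by $WJ$ and integrate by parts. We get
$$c\int WJf^2+\int J\,y^\top(\partial W)y=\int W|J'|\big[2f\,v^\top y-(v^\top y)^2\big]\le\int W|J'|f^2.\tag{15}$$

Let $\sigma$ be the measure induced on $\Gamma$ when $d\Omega\,d\theta$ is sliced along $\delta$. In the coordinates $\theta=\Omega^{1/2}\eta$, it is proportional to $|\Omega|^{1/2}d\Omega$ times the uniform measure on $\{\|\eta\|^2=\delta_0\}$. The image of $dB$ on $\Gamma$ has the same form, with $|\Omega|^{-(p+1)/2}$ in place of $|\Omega|^{1/2}$. Since $W(BB^\top)=w^2(B)\,|B|^{2n-p-2}$, we obtain
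$$\int_\Gamma Wf^2\,d\sigma=L\|F_\psi\|_G^2 .$$
Letting $\varepsilon\to0$ in (15) now gives
$$c\,\|f\|_{\mathcal D}^2+\int_{\mathcal D}y^\top(\partial W)y\le L\|F_\psi\|_G^2.\tag{16}$$
Hence $F_\psi\mapsto f_\psi$ is well defined and extends to a bounded operator $\mathcal P$ on $\mathcal E$.

*Injectivity.* Let $\gamma$ be a smooth function with compact support in $\mathcal S\times(\mathbb R^p\setminus\{0\})$. Put $A:=\gamma\,\theta/\delta$, so that $v^\top A=\gamma$. The divergence theorem and (13) give
$$2\int_\Gamma\gamma\,v^\top y\,d\sigma=\int_{\mathcal D}\big(c\gamma f+y^\top\nabla_\theta\gamma\big),$$
$$2\int_\Gamma\gamma\,(f-v^\top y)\,d\sigma=\int_{\mathcal D}\Big(f\operatorname{div}_\theta A+2\sum_{i,j}y_j\,\partial_{ij}A_i\Big).$$
Adding these identities, we get
$$\Big|\int_\Gamma\gamma f\,d\sigma\Big|\le L(\gamma)\int_{\mathcal D\cap\operatorname{supp}\gamma}\big(|f|+\|y\|\big).$$

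On the support of $\gamma$, both $W$ and the smallest eigenvalue of $\partial W$ are bounded away from zero. We bound the integral of $\|y\|$ by the Cauchy–Schwarz inequality on two regions. On $\{\delta\le\delta_0-\varepsilon\}$ we use (15), whose right side is at most $\varepsilon^{-1}\|f\|_{\mathcal D}^2$. The remaining layer has volume at most $L(\gamma)\varepsilon$, and there we use (16). Altogether,
$$\Big|\int_\Gamma\gamma f\,d\sigma\Big|\le L(\gamma)\Big[\varepsilon^{-1/2}\|\mathcal PF_\psi\|_{\mathcal D}+\varepsilon^{1/2}\|F_\psi\|_G\Big].$$

Both sides are continuous functions of $F_\psi$ for $\|\cdot\|_G$, so this inequality extends to $\mathcal E$. If $\mathcal PF=0$, letting $\varepsilon\to0$ shows that the function defined by $F$ on $\Gamma$ integrates to zero against every $\gamma$. Hence $F=0$. ∎

### 6.4 Proof of Proposition 4.2

The following lemma is the exchange between noise and signal announced in Section 1.2. It is proved in the Appendix.

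**Lemma 6.6.** *Let $a\ge1$ and $b,x\ge0$. There is a probability measure $Q$ on $[0,b+x]$ such that*
$$e^{xr}\Phi_a(br)=\int\Phi_a(ur)\,Q(du)\qquad\text{for all }r\ge0 .$$

Let $K_i$ be the product of the first $i$ factors in (4). We claim that, for any finite signed measure $\nu$ with compact support in $\mathbb R_+^p$, any $b\in\mathbb R_+^i$ and any $x\ge0$,
$$\int e^{x\tau_i}K_i(r,b)\,\nu(dr)\ \ge\ \min_{b'\in\mathbb R_+^i,\ |b'|_1\le|b|_1+x}\ \int K_i(r,b')\,\nu(dr).\tag{17}$$

This is trivial for $i=0$. For $i\ge1$, Lemma 6.6 applied to $(a_i,b_i,x)$ gives
$$e^{x\tau_i}K_i(r,b)=\int\Big[e^{(b_i+x-u)\tau_{i-1}}K_{i-1}(r,b)\Big]\Big[e^{u\tau_{i-1}}\Phi_{a_i}(ur_i)\Big]\,Q(du).$$
For each $u\in[0,b_i+x]$, apply the induction hypothesis to the measure $e^{u\tau_{i-1}}\Phi_{a_i}(ur_i)\,\nu(dr)$, with $b_i+x-u$ in place of $x$. The resulting lower bound has the form $\int K_i(r,(b'',u))\,\nu(dr)$, where $|b''|_1+u\le|b|_1+x$. Integrating with respect to $Q$ proves (17).

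*First part.* Let $b$ minimize $\Psi_\nu$ over $\{|b|_1\le s\}$, and suppose that $\Psi_\nu(b)<0$. Then $x:=s-|b|_1$ is positive. Since $\tau_p=c$ on the support of $\nu$, inequality (17) yields $e^{xc}\Psi_\nu(b)\ge\Psi_\nu(b)$. This is a contradiction.

*Second part.* Let $\nu'$ be a finite signed measure on $\Delta_s$ that annihilates all the $\Psi_\nu$. Then $H(r):=\int K(r,b)\,\nu'(db)$ vanishes on $\Delta_c$. Observe that
$$K(r,b)=\exp\Big(\sum_{i<j}r_ib_j\Big)\prod_j\Phi_{a_j}(r_jb_j)$$
keeps the same form when we exchange $r$ and $b$ and reverse the order of the indices. The first part therefore applies to $H$ and to $-H$, and shows that $H=0$ on $\{r\in\mathbb R^p_+:|r|_1\le c\}$. As $H$ is entire, all its Taylor coefficients vanish.

The coefficient of $r_1^{m_1}\cdots r_p^{m_p}$ in $K(r,b)$ is a homogeneous polynomial in $b$. Its leading monomial for the lexicographic order is $b_1^{m_1}\cdots b_p^{m_p}$. These coefficients thus span all the polynomials, so that $\nu'=0$. The Hahn–Banach theorem concludes the proof. ∎

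## Appendix

For $a>0$, let $Y_a$ have a density proportional to $|y|^{2a-1}e^{-y^2/2}$ on $\mathbb R$. Its even moments are $2^m(a)_m$, so that
$$\mathbb E\,e^{\sqrt{2r}\,Y_a}=\Phi_a(r).\tag{18}$$

**Proof of Lemma 2.1.** On $\mathbb T$, consider the measure $M(dT)=L(a)\prod_jT_{jj}^{2a_j-1}dT$, normalized so that $e^{-\operatorname{tr}(T^\top T)/2}M(dT)$ is a probability. Under this probability the entries of $T$ are independent, $T_{jj}$ is distributed as $|Y_{a_j}|$, and $T_{ij}$ is standard Gaussian for $i<j$.

Let $\epsilon$ be uniform on $\{-1,1\}^p$ and put $u_j=\epsilon_j\sqrt{r_j}$. We define $\psi_\nu$ as the image of the product of $M$, $\nu$ and the law of $\epsilon$ under $(T,r,\epsilon)\mapsto(T^\top T,T^\top u)$. It is carried by $\mathcal X_c$, and $|\psi_\nu|\le\psi_{|\nu|}$.

At the point $(UU^\top,U\eta)$, the exponent in (1) equals $-\frac12\operatorname{tr}[(TU)^\top TU]+u^\top TU\eta$. The map $T\mapsto TU$ has Jacobian $\prod_jU_{jj}^j$. This change of variables produces the factor $\prod_jU_{jj}^{1-j-2a_j}$ and reduces the computation to $U=I$. Then
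$$u^\top T\eta=\sum_j\eta_j\Big(u_jT_{jj}+\sum_{i<j}u_iT_{ij}\Big).$$
Given $u$, the inner sums are centered Gaussian variables with variances $\tau_{j-1}$. They are independent of each other and of the diagonal of $T$. They contribute $\prod_je^{b_j\tau_{j-1}}$. By (18), the diagonal terms averaged over the signs contribute $\prod_j\Phi_{a_j}(b_jr_j)$. ∎

**Proof of Lemma 6.1.** In terms of the singular values $\varsigma_i$ of $B$, we have $w_t(B)=\prod_i(\varsigma_i+\varsigma_i^{-1})^{-t}$. Multiplication by $g$ changes each singular value by a factor at most $\|g\|\vee\|g^{-1}\|$. This proves all the claims that precede (7).

For $t>(p-1)/2$, the multivariate gamma integral in triangular coordinates reads
$$|I+UU^\top|^{-t}=L(t)\int_{\mathbb T}e^{-\operatorname{tr}(T^\top T)-\operatorname{tr}[(TU)^\top TU]}\prod_jT_{jj}^{2t-j}\,dT .$$
By Tonelli's theorem and the left invariance of $d_\ell U$, the integral in (7) equals
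$$L(t)\int_{\mathbb T}e^{-\operatorname{tr}(U^\top U)}\prod_jU_{jj}^{\,s_j+t-p+j-1}\,dU\ \times\ \int_{\mathbb T}e^{-\operatorname{tr}(T^\top T)}\prod_jT_{jj}^{\,t-j-s_j}\,dT .$$
It is finite if and only if all the exponents exceed $-1$, which is (7). For $s=0$, this condition is $t>p-1$. ∎

**Proof of Lemma 6.6.** By weak compactness, we may assume that $b>0$ and $x>0$. Let $Z$ be standard Gaussian and independent of $Y_a$, and put $d:=2a-1\ge1$. By (18), $e^{xr}\Phi_a(br)$ is the Laplace transform of $\sqrt b\,Y_a+\sqrt x\,Z$ at $\sqrt{2r}$. Completing the square in the convolution shows that the density of this variable at $y\neq0$ is proportional to
$$|y|^d\,e^{-y^2/[2(b+x)]}\ \mathbb E\,\big|1+\omega Z/|y|\big|^d,\qquad\omega:=\sqrt{x(b+x)/b}.\tag{19}$$

Since $d\ge1$, the function $V(t):=\frac12(|1+t|^d+|1-t|^d)$ is convex and even. It is therefore nondecreasing on $\mathbb R_+$, with $V(0)=1$. Hence
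$$\mathbb E\,\big|1+\omega Z/|y|\big|^d=1+\int_0^\infty V'(t)\,\mathbb P\big(|Z|>t|y|/\omega\big)\,dt,\qquad V'\ge0 .$$
Polar coordinates give Craig's formula [2]:
$$\mathbb P(|Z|>t)=\frac2\pi\int_0^{\pi/2}e^{-t^2/(2\sin^2\vartheta)}\,d\vartheta .$$
The expectation in (19) is thus a nonnegative mixture of the functions $e^{-\lambda y^2}$ with $\lambda\ge0$. Consequently, (19) is a nonnegative mixture of the functions $|y|^de^{-y^2/(2u)}$ with $0<u\le b+x$.

After normalization, this means that $\sqrt b\,Y_a+\sqrt x\,Z$ is distributed as $\sqrt u\,Y_a$, where $u$ is independent of $Y_a$ and has some law $Q$ on $(0,b+x]$. We conclude by (18). The Jacobians and the gamma integral used in this Appendix are standard; see [1]. ∎
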